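\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Err}{\operatorname{Err}}
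\newcommand{\step}[1]{\par\smallskip\noindent\emph{#1}}

\title[Global rigidity for the free boundary Allen--Cahn equation]{Global rigidity for the free boundary Allen--Cahn equation up to dimension six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that entire classical stable solutions of the free boundary Allen--Cahn equation are one-dimensional in dimensions four, five and six. No bound on the growth of the energy is assumed. In particular, De Giorgi's conjecture for this equation holds in dimensions five and six.
\end{abstract}

\maketitle

\section{\bf Introduction}

Let $u:\R^n\to[-1,1]$ be continuous, with transition region $\Omega=\{|u|<1\}$ and free boundary $\Gamma=\partial\Omega$. We call $u$ an \emph{entire classical solution} of the free boundary Allen--Cahn equation if $\Gamma$ is a smooth hypersurface, $\Omega$ lies locally on one side of it, and $u|_\Omega$ is smooth up to $\Gamma$ and solves
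\begin{equation}\label{eq:fbac}
 \Delta u=0\quad\text{in }\Omega,\qquad |\nabla u|=1\quad\text{on }\Gamma .
\end{equation}
These are the Euler--Lagrange equations of $\int(|\nabla u|^2+\one_{\{|u|<1\}})$, the Allen--Cahn energy with a step potential. Let $\mathbf n$ be the outer normal of $\Omega$, so that $H_\Gamma=\partial_{\mathbf n}|\nabla u|$ is the mean curvature of $\Gamma$, and put
\[
 \cQ(f,\eta)=\int_\Omega\nabla f\cdot\nabla\eta-\int_\Gamma H_\Gamma f\eta .
\]
The solution is \emph{stable} if $\cQ(\phi,\phi)\ge0$ for all $\phi\in C_c^\infty(\R^n)$.

The model was studied by Caffarelli and C\'ordoba \cite{CC}. Near each point of $\Gamma$ it is the one-phase Bernoulli problem, while at large scales $\Omega$ resembles a thickened minimal hypersurface. Flatness of minimizers was treated by Valdinoci \cite{Val}. Nonflat minimizers exist in $\R^8$ \cite{LWW}, and nonflat monotone solutions exist in $\R^9$ \cite{Kam}. Second order estimates and varifold convergence are proved in \cite{An,AT}. The main question for critical points is the \emph{stable De Giorgi conjecture} for \eqref{eq:fbac}:
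\begin{quote}\itshape
For $n\le7$, is every entire classical stable solution one-dimensional?
\end{quote}

Chan, Fern\'andez-Real, Figalli and Serra \cite{CFFS} answered this for $n=3$ and deduced the monotone case for $n=4$. Their proof first classifies stable Bernoulli solutions in $\R^3$ and then uses the Gauss--Bonnet theorem. They raised the higher-dimensional problem in \cite[Remark~1.8]{CFFS}. The Bernoulli classification has since been extended to $\R^4$ by Fern\'andez-Real and Serra \cite{FRS}, and to $\R^5$ and $\R^6$ by Long and Zhou \cite{LZ}, using the cone theorem of \cite{OAIb}. What has been missing is a substitute for Gauss--Bonnet.

For smooth double-well potentials, see \cite{CFFFS,L3} for $n=3$ and \cite{L7} for $n\le7$ under an energy bound. The energy bound is removed for the quartic potential in \cite{OAI}. Those results do not cover \eqref{eq:fbac}. Here distinct layers do not interact at all, so stable solutions can contain arbitrarily many layers and can have energy of order $R^n$ in $B_R$.

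\subsection{Main results}

\begin{theorem}\label{thm:main}
Let $n\le6$, and let $u$ be an entire classical stable solution of \eqref{eq:fbac} in $\R^n$. Then $D^2u\equiv0$ in $\Omega$. Thus either $u$ is constant, or $\Omega$ is a union of parallel slabs of width two, on each of which $u$ is affine.
\end{theorem}

If $\partial_nu>0$ in $\Omega$, then $\partial_nu$ solves the linearized problem and is positive up to $\Gamma$ by Hopf's lemma. Hence $u$ is stable, and we obtain the following.

\begin{corollary}
For $n\le6$, every entire classical solution of \eqref{eq:fbac} with $\partial_nu>0$ in $\Omega$ is one-dimensional.
\end{corollary}

The stable case $n=7$ is not settled here; see Remark~\ref{rem:seven}. Besides classical facts, the proof uses two recent theorems.

\begin{theorem}[{\cite[Corollary~1.3]{LZ}}]\label{thm:LZ}
If $v$ is a classical stable solution of the one-phase Bernoulli problem in $B_R\subset\R^6$ and $0$ lies on its free boundary, then $|D^2v|\le C/R$ in $B_{R/2}\cap\{v>0\}$.
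\end{theorem}

\begin{theorem}[\cite{Maz}; see also \cite{CL,CLMS,HLW}]\label{thm:Maz}
Every complete connected two-sided stable minimal hypersurface immersed in $\R^6$ is a hyperplane.
\end{theorem}

\subsection{Strategy of the proof and organization of the paper}

These two theorems reduce the problem to excluding a discrete set $Z$ of \emph{cores}, where the solution is curved at unit scale. Away from $Z$, the set $\Omega$ consists of almost minimal layers. The difficulty is that we have no useful bound on their number.

\step{1. Walls.} A stack of nearly flat layers passing close to a core acts as a \emph{wall}, which tilted layers cannot cross. A Hardy inequality then shows that tilted layers have area $O(\theta^{26/5})$ in a ball of relative radius $\theta$ around the core.

\step{2. Curvature growth.} A core forces tilted area at least $c\theta^5$. If the curvature energy in $B_\rho$ were $O(\rho^3)$, every large stack would be a wall, and the two estimates would conflict. So the curvature energy around every core is much larger than $\rho^3$.

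\step{3. Truncation by the gap.} The gap $w$ between consecutive layers is almost a positive Jacobi field. Since $\int w$ is bounded by a volume, truncating the tilt at the level $w/\rho$ costs only $O(\rho^3)$, whatever the number of layers. The curvature found in part 2 pays for this. It follows that many tilted layers have bounded gaps. Finally, $w\ge2$ because layers have thickness. This makes high negative powers of $w$ bounded subsolutions. They produce a wall and force arbitrarily fast decay near it, contradicting polynomial growth.

\smallskip
The tilt inequality goes back to Schoen and Simon \cite{SS}, and for phase transitions to Sternberg--Zumbrun \cite{SZ} and Tonegawa \cite{Ton}. Combining a truncated tilt with De Giorgi iteration is Bellettini's idea \cite{Bel}. The detection of cores follows \cite{FRS,LZ,L7}. Gaps between layers are used as Jacobi fields in \cite{CM}, and the proof in \cite{OAI} measures the proximity of sheets by a penalized reach.

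Section~\ref{sec:layers} describes layers, cores and gaps. Section~\ref{sec:tilt} proves the truncated tilt inequalities, and Section~\ref{sec:walls} treats walls. Section~\ref{sec:growth} proves the curvature growth, and Section~\ref{sec:proof} proves Theorem~\ref{thm:main}.

\section{\bf Layers, cores and gaps}\label{sec:layers}

Adding variables preserves stability, so we take $n=6$ and let $u$ be a nonconstant entire classical stable solution. We write $X\lesssim Y$ for $X\le CY$, where $C$ is universal unless indicated. Fix a smooth nondecreasing function $\zeta$ with $\zeta=0$ on $(-\infty,1]$ and $\zeta=1$ on $[2,\infty)$.

\subsection{Estimates at unit scale}

Let $d_\Omega$ be the path distance in $\Omega$. Since $\Omega$ is locally one-sided, every compactly supported $d_\Omega$-Lipschitz function is an admissible test function. Set
\[
 P=1-|\nabla u|^2,\qquad \cA^2=|D^2u|^2-|\nabla|\nabla u||^2,\qquad
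 \cB(f,\eta)=\int_\Omega\bigl(|\nabla u|^2\nabla f\cdot\nabla\eta-\cA^2f\eta\bigr).
\]
Each derivative of $u$ is harmonic and satisfies $\partial_{\mathbf n}f=H_\Gamma f$ on $\Gamma$. This gives the Sternberg--Zumbrun form of stability:
\begin{equation}\label{eq:SZ}
 \cQ(|\nabla u|f,|\nabla u|\eta)=\cB(f,\eta),\qquad \cB(\xi,\xi)\ge0 .
\end{equation}
Harmonicity gives $\cA^2\ge|D^2u|^2/6$. We measure curvature by
\[
 a(x)^2=\int_\Omega e^{-d_\Omega(x,y)/100}|D^2u(y)|^2\,dy ,
 \qquad\text{so that}\quad a(y)\le e^{d_\Omega(x,y)/200}a(x).
\]

\begin{lemma}\label{lem:unit}
We have $|\nabla u|\le1$, $a\lesssim1$ and $|D^ku|\le C_ka$ for $k\ge2$. For every test function $\xi$,
\begin{equation}\label{eq:form}
 \int_\Omega a^2\xi^2\lesssim\int_\Omega|\nabla\xi|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $B_d(x)\subset\Omega$ touches $\Gamma$ where $u=\mp1$. Harnack's inequality and Hopf's barrier give $1\pm u(x)\lesssim d$, so $|\nabla u|\lesssim1$. Thus, in a ball of universal radius around any point of $\Gamma$, one of $1\pm u$ is a classical stable Bernoulli solution. Theorem~\ref{thm:LZ} bounds $D^2u$, and the hodograph transform bounds the higher derivatives.

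Consequently $(\Omega,d_\Omega)$ has bounded geometry, and its balls have volume $O(r^6)$. Pointed sequences subconverge smoothly to a connected flat manifold with boundary, carrying a solution that satisfies \eqref{eq:SZ}. We call this an \emph{intrinsic limit}. If $\sup|\nabla u|>1$, the supremum is attained at an interior point of an intrinsic limit. The limit is then affine with slope greater than one. It is bounded, so it has a boundary, which is impossible.

Consider a small ball centered on $\Gamma$. The Poincar\'e and trace inequalities give an affine function $\ell$ of unit slope, with $\nabla\ell$ close to $\nabla u$ in the ball, such that $\|u-\ell\|_{L^2}\lesssim\|D^2u\|_{L^2}$. The harmonic function $u-\ell$ satisfies the oblique condition $(\nabla u+\nabla\ell)\cdot\nabla(u-\ell)=0$ on $\Gamma$. Schauder estimates therefore give $|D^ku|\le C_ka$ near $\Gamma$, and interior estimates give it elsewhere.

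Finally, insert $\xi(x)^2\le2\xi(y)^2+2|\xi(x)-\xi(y)|^2$ in the definition of $a$. The first term is controlled by \eqref{eq:SZ}. The second is controlled by the bound on $D^2u$ and the Poincar\'e inequality along chains of unit balls.
\end{proof}

\subsection{Layers and cores}

For a small universal $\delta_0$, let $Z$ be a maximal $1$-separated subset of $\{z\in\Gamma:a(z)\ge\delta_0\}$. Its points are the \emph{cores}. Write $N(B)=\#(Z\cap B)$ and $D=\dist(\cdot,Z)$. For a large universal $L$, put
\[
 \Sigma=\{u=0\}\cap\{\dist(\cdot,\Gamma)<2\}\cap\{D>L\}.
\]

\begin{lemma}\label{lem:layers}
If $Z=\varnothing$, then $D^2u\equiv0$. Otherwise $\Sigma$ is a smooth embedded hypersurface, with normal $\nu=\nabla u/|\nabla u|$, second fundamental form $A$ and mean curvature $H$. Its normal segments in $\Omega$ sweep out an open set $\cS$. The foot point and the value of $u$ identify $\cS$ with $\Sigma\times(-1,1)$, with metric distortion $O(a)$. On $\cS$,
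\begin{equation}\label{eq:layers}
 a\lesssim D^{-1},\qquad |P|+|\nabla P|\lesssim a^2,\qquad
 \cA^2=|A|^2+O(a^3),\qquad |H|+|\nabla H|\lesssim a^3 .
\end{equation}
Every point of $\Omega\setminus\cS$ satisfies $D\le2L$ or $\dist(\cdot,\Gamma)\ge D/2$.
\end{lemma}

\begin{proof}
\emph{Step 1: The region where $a$ is small.}
Let $z\in\Gamma$ and $\alpha=a(z)\ll\delta_1$, where $\delta_1$ is small and universal. Within path distance $200\log(\delta_1/\alpha)$ of $z$ we have $a\le\delta_1$, and $\nabla u$ varies by $O(\delta_1)$. There $\Omega$ is a layer between two graphs of small slope, over coordinates $x_1,\dots,x_5$ centered at $z$.

The function $\cos(6u/5)\sum_i\cosh(x_i/2)$ is a positive strict supersolution in the layer. It grows with exponential rate at least $1/5$. We have $-\Delta P=2|D^2u|^2$, $P=0$ on $\Gamma$, and $0\le P\le1$. Comparison shows that the lateral boundary contributes $O(\alpha^{40})$ near $z$. Hence $P$ and its derivatives are $O(\alpha^2)$ there.

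Differentiating $D^2u\,\nabla u=-\nabla P/2$ gives $D^3u(\nabla u,\cdot,\cdot)=O(a^2)$. So $|D^2u|^2=|A|^2+O(a^3)$, with $A$ evaluated at the foot point. In the coordinates $(x,s)\in\Sigma\times(-1,1)$, the Laplacian differs from $\partial_s^2+\Delta_\Sigma$ by terms with coefficients $O(a)$. Therefore $P(x,s)-P(x,-s)$ solves $(\partial_s^2+\Delta_\Sigma)f=O(a^3)$ and vanishes for $s=\pm1$. All these estimates persist under differentiation. The same barrier and Schauder estimates show that this odd part is $O(a^3)$ in $C^2$. Since $\Delta u=0$, we have $H=\pm\partial_\nu P/(2|\nabla u|^2)$, and the bounds on $H$ follow.

\step{Step 2: Decay of $a$.}
We claim that, for small $\delta_0$, if $a<\delta_0$ on $\Gamma$ within path distance $R$ of $z$, then $a(z)\lesssim1/R$. Otherwise, letting $\delta_0\to0$ and point-picking, we find $z_j$ with $\alpha_j=a(z_j)\to0$ and $a\le2\alpha_j$ within distance $j/\alpha_j$.

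Dilate the middle surfaces $\{u=0\}$ by $\alpha_j$. They have bounded curvature, and their mean curvature tends to zero in $C^1$ by Step 1. They converge in $C^2$ to a complete two-sided minimal immersion. It is stable by \eqref{eq:SZ}. It is not flat, by the definition of $a(z_j)$ and $|D^2u|^2=|A|^2+O(a^3)$. This contradicts Theorem~\ref{thm:Maz}.

The claim gives $a\lesssim1/D$, and also the statement for $Z=\varnothing$. If $D(x)>2L$ and $\dist(x,\Gamma)<D(x)/2$, the nearest point of $\Gamma$ bounds a layer, and this layer contains $x$.
\end{proof}

\emph{From now on we assume $Z\ne\varnothing$ and seek a contradiction.} Functions on $\Sigma$ are extended to $\cS$ by making them constant along normals. Lemma~\ref{lem:layers} gives $\cH^5(\Sigma\cap B_r)\lesssim r^6$ for $r\ge1$. Together with \eqref{eq:SZ} and \eqref{eq:form}, it shows that for $\xi$ compactly supported in $\Sigma\cap\{D\ge\Lambda\}$,
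\begin{equation}\label{eq:stab}
 \int_\Sigma a^2\xi^2\lesssim\int_\Sigma|\nabla\xi|^2,\qquad
 \int_\Sigma|A|^2\xi^2\le(1+C/\Lambda)\int_\Sigma|\nabla\xi|^2 .
\end{equation}
Since $a\gtrsim1$ near each core, \eqref{eq:form} also gives
\begin{equation}\label{eq:E}
 E(B_r):=N(B_r)+\int_{\cS\cap B_r}a^2\lesssim r^{-2}|\Omega\cap B_{2r}|\lesssim r^4\qquad(r\ge2).
\end{equation}

For a unit vector $e$, let $v=|\nabla u-(\partial_eu)e|$ and define the \emph{tilt} $g=g_e=v/|\nabla u|$. Where $v>0$, let $W$ be the $4$-plane orthogonal to $e$ and $\nabla u$, and set $T=\sum_i|D^2u\,w_i|^2$ for an orthonormal basis $(w_i)$ of $W$. Set $T=0$ where $v=0$. Then
\begin{equation}\label{eq:T}
 \Delta v\ge T/v,\qquad \partial_{\mathbf n}v=H_\Gamma v,\qquad
 |D^2u|^2\lesssim T+a^4\quad\text{a.e.\ in }\cS .
\end{equation}
The last bound holds because $D^2u$ is trace free and $D^2u\,\nabla u=O(a^2)$. The latter also shows that $g$ varies by $O(a^2)$ along normal segments. For a small $\delta>0$, let $\widetilde T$ equal $T$ on $\{v>2\delta\}\cup\{|\nabla u|>1/2\}$ and zero elsewhere.

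\begin{lemma}\label{lem:core}
There is $c>0$ such that, for all small $\delta$, all $z\in Z$, all $e$ and all large $\rho$,
\[
 \int_{B_1(z)}\widetilde T\ge c,\qquad
 E(B_{\rho/2}(z))\lesssim\int_{B_\rho(z)}\widetilde T+\rho^2 .
\]
\end{lemma}

\begin{proof}
If the first bound fails as $\delta\to0$, we obtain an intrinsic limit with $a\ge\delta_0$ at the base point and $T=0$ near it. If $v\equiv0$ there, the limit is affine. Otherwise $W$ is locally constant on an open set. By analyticity the limit is then a product of a two-dimensional solution with $\R^4$. The two-dimensional factor has quadratic area growth, so \eqref{eq:SZ} with a logarithmic cutoff gives $\cA\equiv0$. Both cases contradict $a\ge\delta_0$.

For the second bound, let $\eta$ be a cutoff between $B_{\rho/2}(z)$ and $B_{3\rho/4}(z)$. Insert $\eta(x)^2\le2\eta(y)^2+C|x-y|^2\rho^{-2}$ in the definition of $a$. A path from $x\in\cS$ to $y\notin\cS$ passes within $2L$ of a core. Using \eqref{eq:form} and \eqref{eq:E} for the terms with the factor $\rho^{-2}$, we get
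\[
 \int_\cS a^2\eta^2\le C\int_\cS|D^2u|^2\eta^2+C_L\sum_{z'\in Z}\eta(z')^2+C_L\rho^2 .
\]
Now use \eqref{eq:T}, absorb $a^4\lesssim L^{-2}a^2$ by taking $L$ large, and apply the first bound at each core.
\end{proof}

\subsection{The gap}

For $x\in\Sigma$ with $D(x)>2L$, let $w(x)\in(0,\infty]$ be the first $t>0$ with $x+t\nu(x)\in\Sigma$. When $w(x)$ is finite, write $y(x)=x+w\nu$. For a large universal $\Lambda_0$, put $\cO=\{w<D/\Lambda_0\}$ and $\widetilde w=\min\{w,D/\Lambda_0\}$. On $\cO$ set $b=a+a\circ y+|\nabla\log w|$.

\begin{lemma}\label{lem:gap}
We have $w\ge2$, $|\nabla\widetilde w|\lesssim\widetilde w/D$, $b\lesssim1/D$, and $\int_{\Sigma\cap B_s(z)}\widetilde w\lesssim s^6$ for $z\in Z$. For $\eta\ge0$ and $\xi$ compactly supported in $\cO$,
\begin{equation}\label{eq:gap}
 \Bigl|\int_\Sigma(\nabla w\cdot\nabla\eta-|A|^2w\eta)\Bigr|\lesssim\int_\Sigma\frac wD\,w\,(b^2\eta+b|\nabla\eta|),
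 \qquad \int_\Sigma b^2\xi^2\lesssim\int_\Sigma|\nabla\xi|^2 .
\end{equation}
The same bounds hold for functions on the layers over $\cO$, with $\cB(w,\eta)$ on the left of the first.
\end{lemma}

\begin{proof}
The normal ray meets $\{u=1\}$ before returning to $\{u=0\}$, so $w\ge2$. At $x\in\cO$, the sheets through $x$ and $y(x)$ are disjoint graphs over a disc of radius $cD$, with curvature $O(1/D)$. Their difference is positive and solves a divergence form equation with right side $O(D^{-3})$. The Harnack and gradient estimates give $|\nabla w|\lesssim w/D$. The normal segments of length $\widetilde w$ have Jacobian close to one. They cover each point at most twice, once from each adjacent sheet. This proves the integral bound on $\widetilde w$.

The area element of a normal graph is $J(w,p)=\det(I-wA)\sqrt{1+|(I-wA)^{-1}p|^2}$, where $p=\nabla w$. We have
\[
 J_p=p+O\bigl((w|A|+|p|^2)|p|\bigr),\qquad
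 J_w=-w|A|^2+O\bigl(|H|+w^2|A|^3+|A||p|^2\bigr).
\]
The first variation $J_w-\operatorname{div}J_p$ is $O(|H\circ y|)$. With \eqref{eq:layers}, this gives the first bound in \eqref{eq:gap}.

The map $y$ is injective, because $y(x)$ is always reached from the side of its sheet where $u$ is positive. It is also locally bi-Lipschitz. Hence \eqref{eq:stab} applies to $a\circ y$ as well as to $a$. Testing the first bound with $\xi^2/w$ controls $\int|\nabla\log w|^2\xi^2$, once $\Lambda_0$ is large. The last assertion follows from the product coordinates on $\cS$.
\end{proof}

\section{\bf Truncated tilt inequalities}\label{sec:tilt}

Fix a unit vector $e$ and the exponent $p=16$. We truncate the tilt at a level $\sigma_0$, starting at distance $\rho$ from the cores. There are two cases:
\begin{itemize}
\item[(I)] $\rho=4L$, and $\sigma_0=\kappa$ is a small constant;
\item[(II)] $\rho$ is large, and $\sigma_0=\widetilde w/\rho$.
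\end{itemize}
Put $\sigma=\sigma_0\zeta(D/\rho)$ in $\cS$ and $\sigma=0$ elsewhere. Let $\lambda=(1-\sigma/g)_+$, with $\lambda=1$ where $\sigma=0$. For a large universal $C_0$, define
\[
 \cU=\{x\in\R^6:D\le C_0\rho\}\cup\{x\in\cS:g>\sigma_0\}.
\]
We write $\cU_{e,\kappa}$ for this set in case (I), and $\cU_e$ in case (II). Let $Z_\rho$ be a maximal $\rho$-separated subset of $Z$. For $s\ge C_0\rho$, set
\[
 \Err_s(\phi)=\|\nabla\phi\|_\infty^2\,N(\supp\phi+B_s)+\|\phi\|_\infty^2\,s^{-p}|\supp\phi| .
\]

\begin{proposition}\label{prop:tilt}
Let $M=\kappa$ in case \textup{(I)} and $M=\rho^3$ in case \textup{(II)}. For $\phi\in\operatorname{Lip}_c(\R^6)$,
\begin{equation}\label{eq:tilt}
 \sum_{z\in Z}\phi(z)^2+\int_{\{D\le\rho\}}\widetilde T\phi^2+\int_\cS g^2|\nabla\lambda^p|^2\phi^2
 \le C\int_\cU|\nabla\phi|^2+CM\sum_{z\in Z_\rho}\phi(z)^2+C_\rho\Err_s(\phi),
\end{equation}
where $C$ does not depend on $e$, $\kappa$ or $\rho$.
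\end{proposition}

\begin{proof}
\emph{Step 1: The test function.}
Let $G=g\lambda^p$ and $F=\bigl(|\nabla u|G-\delta(1-\zeta(4|\nabla u|))\bigr)_+$. Outside $\cS$ we have $|\nabla u|\lesssim1/D$, by Lemma~\ref{lem:layers} and interior estimates. Hence $F$ vanishes outside $\cU$ if $C_0\gg1/\delta$. Stability gives
\[
 0\le\cQ(F\phi,F\phi)=\cQ(F,F\phi^2)+\int F^2|\nabla\phi|^2 .
\]
Where $|\nabla u|<3/4$, we are away from $\Gamma$ and $\sigma=0$. There $\Delta F\ge\one_{\{F>0\}}(T/v-C\delta\one_{\{D\le C\}})$.

Where $|\nabla u|>1/2$, we have $F=|\nabla u|G$. By \eqref{eq:SZ} and \eqref{eq:T}, $\cB(g,\eta)\le-\int T\eta/g$ for $\eta\ge0$ supported there. As a function of $(g,\sigma)$, the quantity $G$ is convex and one-homogeneous, and
\[
 \partial_gG\ge\lambda^{p-1},\qquad \partial_\sigma G=-p\lambda^{p-1},\qquad
 D^2G[(\nabla g,\nabla\sigma)]=p(p-1)g\lambda^{p-2}|\nabla\lambda|^2 .
\]
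Define
\[
 I=\int_\cS\bigl(\lambda^{2p-1}T+g^2|\nabla\lambda^p|^2\bigr)\phi^2,\qquad
 R=\bigl(-\cB(\sigma,g\lambda^{2p-1}\phi^2)\bigr)_+ .
\]
The chain rule shows that the second region contributes at most $-cI+pR$ to $\cQ(F,F\phi^2)$. Therefore
\begin{equation}\label{eq:basic}
 I+\int_{\{D\le\rho\}}\widetilde T\phi^2\lesssim X+\delta\int_{\{D\le C\}}\phi^2+R,
 \qquad X:=\int_\cU|\nabla\phi|^2 .
\end{equation}

\step{Step 2: The switching region.}
Put $\cR=\int_{\cS\cap\{D\ge\rho\}}\sigma_0D^{-2}(\rho/D)^p\phi^2$ and $\zeta_1=\zeta(D/(\Lambda_1\rho))$, with $\Lambda_1\ge2$ to be fixed. In $R$, split the test function using $1=\zeta_1^2+(1-\zeta_1^2)$. In the region $\rho\le D\le2\Lambda_1\rho$ we have
\[
 |\nabla\sigma|\lesssim\sigma_0/D,\qquad \cA\lesssim1/D,\qquad
 |\nabla(g\lambda^{2p-1})|\lesssim|\nabla g|+|\nabla\sigma|\le C(\Lambda_1)/D .
\]
So all terms containing $1-\zeta_1^2$ or $\nabla\zeta_1$ are at most $C(\Lambda_1)(X+\cR)$. It remains to estimate the terms carrying the factor $\zeta_1^2$, where $\sigma=\sigma_0$.

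\step{Step 3: Case \textup{(II)}.}
Take $\Lambda_1\ge2\Lambda_0$. Where $\lambda\zeta_1>0$, we have $\widetilde w=w<\rho$ and $w/D=\sigma\rho/D$. Also $|\nabla(g\lambda^{2p-1})|\lesssim\lambda^{2p-2}b$. Let $\xi=\sigma\lambda^p\phi\zeta_1$. By \eqref{eq:gap} and Young's inequality,
\[
 R\le C\int\frac\rho D\,\sigma^2\lambda^{2p-2}b^2\phi^2\zeta_1^2+C(X+\cR)
 \le\eps\int b^2\xi^2+C_\eps(X+\cR).
\]
The identity $\sigma=g(1-\lambda)$ gives $|\nabla\sigma|\le|\nabla g|+g|\nabla\lambda|$, and \eqref{eq:T} gives $|\nabla g|^2\lesssim T+a^4$. Moreover $\sigma\ge2/\rho$, so $a^4\lesssim\Lambda_1^{-2}\sigma^2b^2$. Hence
\[
 \int b^2\xi^2\lesssim\int|\nabla\xi|^2\lesssim I+\Lambda_1^{-2}\int b^2\xi^2+C(\Lambda_1)(X+\cR).
\]
Fixing $\Lambda_1$ large, we obtain $R\le C\eps I+C_\eps(X+\cR)$.

\step{Step 4: Case \textup{(I)}.}
Take $\Lambda_1=2$ and $\xi=G\phi\,\zeta(D/(2L))$. The remaining term is
\[
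 \kappa\int\cA^2g\lambda^{2p-1}\phi^2\zeta_1^2\le C\kappa I+C\kappa\int a^4g\lambda^{2p-1}\phi^2\zeta_1^2 .
\]
Since $\kappa\le g$ on the support, we have $\kappa a^4g\lambda^{2p-1}\le\eps a^2G^2+C_\eps\kappa a^{4p+2}$. Thus
\[
 R\le C\kappa I+\eps\int a^2\xi^2+C_\eps(X+\cR).
\]
Next, \eqref{eq:form} gives $\int a^2\xi^2\lesssim\cB(\xi,\xi)+\int\cA^2\xi^2$. Compute $\cB(\xi,\xi)$ as in Step 1, and use $\cA^2\lesssim T+L^{-2}a^2$. For large $L$ we find
\[
 \int a^2\xi^2\lesssim R+X+I+\int_{\{D\le4L\}}\phi^2 .
\]
Hence $R\le C(\eps+\kappa)I+C\eps\int_{\{D\le4L\}}\phi^2+C_\eps(X+\cR)$.

\step{Step 5: Conclusion.}
Insert these bounds in \eqref{eq:basic}. By Lemma~\ref{lem:core}, the left side controls $\sum_Z\phi(z)^2$ up to $\Err_s(\phi)$. We can therefore fix $\delta$ and $\eps$ so small that the terms they multiply are absorbed, for all small $\kappa$.

To estimate $\cR$, cover each dyadic region $\{D\approx t\}$, $\rho\le t\le s/2$, by balls $B_{Ct}(z)$ with $z\in Z_\rho$. On such a ball, $\int\sigma_0D^{-2}$ is at most $C\kappa t^4$ in case (I). It is at most $Ct^4/\rho$ in case (II), by Lemma~\ref{lem:gap}. Use $\phi^2\le2\phi(z)^2+Ct^2\|\nabla\phi\|_\infty^2$ and sum over $t$. The region $\{D\ge s/2\}$ produces the second term of $\Err_s$. This gives $\cR\le CM\sum_{Z_\rho}\phi(z)^2+C_\rho\Err_s(\phi)$.
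\end{proof}

In case (I), the term containing $M$ is absorbed for $\kappa\le\kappa_0$, where $\kappa_0$ is universal. Thus
\begin{equation}\label{eq:tiltI}
 \sum_{z\in Z}\phi(z)^2+\int_\cS g^2|\nabla\lambda^p|^2\phi^2\lesssim\int_{\cU_{e,\kappa}}|\nabla\phi|^2+\Err_s(\phi).
\end{equation}

\begin{corollary}\label{cor:DG}
For all $z\in Z$, all $e$ and all $r\ge1$, we have $|\cU_{e,\kappa_0/2}\cap B_r(z)|\gtrsim r^5$.
\end{corollary}

\begin{proof}
We may assume that $r$ is large. For $\xi$ compactly supported in $\cS$, apply the Michael--Simon inequality \cite{MS} to the average of $\xi$ along normals. The term containing $H^2$ is controlled by \eqref{eq:stab}. With the Poincar\'e inequality along normals, this gives
\[
 \int\xi^2\lesssim\bigl(1+|\supp\xi|^{2/5}\bigr)\int|\nabla\xi|^2 .
\]
Let $\kappa_i=(1-2^{-i-1})\kappa_0$, $r_i=(1+2^{-i})r/2$ and $Y_i=|\cU_{e,\kappa_i}\cap B_{r_i}(z)|$. Note that $Y_i\gtrsim N(B_{r_i}(z))\ge1$.

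Use \eqref{eq:tiltI} with $\kappa=\kappa_i$, with $s=2^{-i-5}r$, and with a cutoff $\phi$ that equals one on $B_{r_{i+1}+s}(z)$ and vanishes outside $B_{r_i-s}(z)$. As long as $s\ge\sqrt r$, its right side is at most $C4^ir^{-2}Y_i$. Apply the inequality above to $\xi=\lambda^p\phi\,\zeta(D/(8L))$. On $\cU_{e,\kappa_{i+1}}\cap\{D>C_0\rho\}$ we have $\lambda\gtrsim2^{-i}$, and the rest of $Y_{i+1}$ is bounded by $C\sum\phi(z')^2$. Therefore
\[
 Y_{i+1}\le C^{i+1}r^{-2}Y_i^{7/5}.
\]
If $Y_0/r^5$ were small, then $Y_i/r^5\le\exp(-(7/5)^i)$. For $2^i\approx\sqrt r/32$, this contradicts $Y_i\gtrsim1$.
\end{proof}

\section{\bf Walls and decay of the tilted area}\label{sec:walls}

Throughout this section, $z_j\in Z$, $r_j\to\infty$ and $\Sigma_j=(\Sigma-z_j)/r_j$. A \emph{weight} is a nonnegative Lipschitz function on $\Sigma_j$ that vanishes where $D\le2L$. The functions $D$ and $w$ keep their original units. We pass to subsequences freely.

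\subsection{Walls cannot be crossed}

\begin{definition}
A hyperplane $\Pi$ with unit normal $e$ is a \emph{wall} in a ball $B$ if there are weights $\alpha_j$ such that
\[
 \sup_j\int_B\bigl(\alpha_j^2+|\nabla\alpha_j|^2+|A|^2\alpha_j^2\bigr)<\infty,\qquad
 \int_B\alpha_j^2g_e^2\to0,
\]
and $\alpha_j^2\cH^5\rightharpoonup\varpi^2\cH^5\llcorner\Pi$ in $B$, with $\varpi>0$ outside a set of zero capacity.
\end{definition}

Suppose that the two displayed conditions hold and that the limit measure lives on $\Pi=\{x_6=0\}$. Multiply $\alpha_j$ by cutoffs to $\{g\le1/2\}$ and $\{|x_6|\le\delta_j\}$, where $\delta_j\to0$ slowly. The bounds and the limit do not change. On the support of $\alpha_j$, the surface is now locally a graph. Define the \emph{marginal} $\varpi_j$ by $\varpi_j(x')^2=\sum\alpha_j^2$, summing over the points above $x'$. By Cauchy--Schwarz, $|\nabla\varpi_j|^2\lesssim\sum|\nabla\alpha_j|^2$. So the limit automatically has the form $\varpi^2\cH^5\llcorner\Pi$, with $\varpi_j\rightharpoonup\varpi$ in $H^1_{\rm loc}$.

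\begin{lemma}\label{lem:cross}
Let $\Pi$ be a wall in $B$ with normal $e$. Let $f_j$ be weights supported in $\{g_e\ge\kappa\}$, and suppose that
\[
 f_j^2\cH^5\rightharpoonup\mathfrak m,\qquad (|\nabla f_j|^2+|A|^2f_j^2)\cH^5\rightharpoonup\mathfrak e
\]
as Radon measures in $B$. There is $C=C(\kappa)$ such that
\[
 \mathfrak m(B_\eta(y))\le C\eta^2\,\mathfrak e(B_{C\eta}(y))\qquad
 \text{whenever }y\in\Pi\text{ and }B_{2C\eta}(y)\subset B .
\]
In particular, $\mathfrak m(\{\dist(\cdot,\Pi)<\eta\})=O(\eta^2)$ on compact subsets of $B$.
\end{lemma}

\begin{proof}
Let $\Pi=\{x_6=0\}$. Using a partition of unity in $\nu$, whose gradient is $O(|A|)$, we may assume that $|\nu_1|\ge\kappa/2$ on $\supp f_j$. There $\Sigma_j$ is locally a graph over $(x'',x_6)$, where $x''=(x_2,\dots,x_5)$. Slice by the planes $x''=\text{const}$. In each slice, $\{f_j>0\}$ consists of arcs that are graphs over $x_6$, with slope at most $2/\kappa$.

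Fix $\eps>0$. On almost every line parallel to the $x_1$-axis, $\varpi$ is continuous and positive. Also $\varpi_j\to\varpi$ in $L^2$, with bounded gradients. Hence there is $c>0$ with the following property for large $j$. Outside a set of slices of measure $\eps$, we have $\varpi_j\ge c$ and $\int\sum|\partial_1\alpha_j|^2dx_1\le1/c$ on the part of the line in $B_{C\eta}(y)$.

In such a \emph{good} slice, every interval of length $\ell<c^3$ is spanned by a single arc of $\{\alpha_j>0\}$. Indeed, otherwise $\alpha_j$ would reach zero over the interval on every arc above its midpoint. This would give $\varpi_j^2\le\ell/c<c^2$ at the midpoint.

Take $\eta'\ll\min\{\kappa c^3,\eta\}$. In a good slice, no arc of $\{f_j>0\}$ near $y$ joins $x_6=-\eta'$ to $x_6=\eta'$. Such an arc would meet a spanning arc of $\{\alpha_j>0\}$. Since $\Sigma_j$ is embedded, it would then be contained in the spanning arc. But that arc lies in $\{|x_6|\le\delta_j\}$, and $\delta_j<\eta'$ for large $j$.

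Consequently, each arc through a point of $B_\eta(y)$ reaches a zero of $f_j$ within $B_{C\eta}(y)$. The one-dimensional Poincar\'e inequality gives the desired estimate for the good slices.

After a spatial cutoff, the function $x''\mapsto\int\sum f_j^2\,dx_6$ is bounded in $W^{1,1}(\R^4)$, and hence in $L^{4/3}$. So the other slices contribute $O(\eps^{1/4})$. Let $j\to\infty$ and then $\eps\to0$. The last assertion follows by covering.
\end{proof}

\subsection{A Hardy inequality at a wall}

Fix a unit vector $e$, a small $\kappa>0$ and $s=0.77$. On $\Sigma$, put $\mathsf G=(g_e^s-\kappa^s)_+$. We claim that, in the weak sense,
\begin{equation}\label{eq:G}
 \Delta\mathsf G\ge-0.62\,|A|^2\mathsf G-C_\kappa a^3\one_{\{\mathsf G>0\}} .
\end{equation}
Write $g=\sin\vartheta$, and let $\xi$ be the unit tangent vector along the projection of $e$. We have $\Delta\nu=-|A|^2\nu\pm\nabla H$. On $\{g\ge\kappa\}$ this gives
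\[
 \Delta g^s=sg^s\bigl[\cot^2\vartheta\,\bigl(|A|^2-(2-s)|A\xi|^2\bigr)-|A\xi|^2\bigr]+O(|\nabla H|).
\]
Moreover $|A\xi|^2\le\frac45|A|^2+O(a^4)$, since $A$ is a $5\times5$ matrix with trace $O(a^3)$. Hence
\[
 \Delta g^s\ge g^s|A|^2\bigl(0.012\cot^2\vartheta-0.616\bigr)-C_\kappa a^3 .
\]
The first term is nonnegative for $g\le1/10$. For $g\ge1/10$ we have $0.616\,g^s\le0.62\,\mathsf G$ if $\kappa$ is small. This proves \eqref{eq:G}.

We use two families of weights $F\chi$, where $F=f^{\beta+1}$ and $\Lambda$ is large:
\begin{itemize}
\item[(i)] $f=\mathsf G$, $\ \beta=8/5$, $\ \chi=\zeta(D/\Lambda)$;
\item[(ii)] $f=\mathsf G^3w^{-2}$, $\ \beta\ge8/5$ arbitrary, $\ \chi=1-\zeta(\Lambda w/D)$.
\end{itemize}
In both cases $D\ge\Lambda$ on $\supp\chi$, and $|\nabla\chi|\lesssim1/D$. In the original units, for $z\in Z$ and $r\ge\Lambda$,
\begin{equation}\label{eq:cut}
 \int_{\Sigma\cap B_r(z)}F^2|\nabla\chi|^2\lesssim\Lambda^4N(B_{3r}(z)).
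\end{equation}
In case (i) this is the volume bound. In case (ii), Lemma~\ref{lem:gap} shows that $\{w\approx D/\Lambda,\ D\approx t\}$ has area $O(\Lambda t^5)$ per core. Since $F\le w^{-2}$, the sum over dyadic $t\gtrsim\Lambda$ converges. The same argument proves \eqref{eq:cut} with $F$ replaced by $w^{-q}$, for any $q\ge2$.

\begin{lemma}\label{lem:decay}
Let $\Lambda=\Lambda_j\to\infty$ and $0<\theta<1/100$. Suppose that
\[
 \int_{\Sigma\cap B_{4r_j}(z_j)}F^2\chi^2\le m_j,\qquad
 \Lambda_j^4N(B_{12r_j}(z_j))=o(r_j^{-2}m_j).
\]
Suppose also that there is a wall $\Pi$ in $B_3$ which meets $B_{2\theta}$ and whose normal makes an angle at most $\kappa/2$ with $\pm e$. Then
\[
 \limsup_{j\to\infty}\,m_j^{-1}\int_{\Sigma\cap B_{\theta r_j}(z_j)}F^2\chi^2\le C(\beta,\kappa)\,\theta^{2\beta+2}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: The subsolution inequality.}
Put $\tau=0.62$ in case (i) and $\tau=0$ in case (ii). In both cases
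\[
 \tau<\tau_*:=(2\beta+1)/(\beta+1)^2,
\]
since $\tau_*=105/169$ when $\beta=8/5$. In case (ii), $f$ is a convex one-homogeneous function of $(\mathsf G,w)$, and $3\cdot0.62-2<0$. So \eqref{eq:G} and \eqref{eq:gap} give $\Delta f\ge-\tau|A|^2f$ in both cases, up to errors.

Test this with $f^{2\beta+1}\phi^2$, where $\phi$ is supported in $\supp\chi$, and put $U=F\phi$. The error from \eqref{eq:gap} is at most $C\Lambda^{-1}\int(b^2U^2+|\nabla U|^2)$. The error from \eqref{eq:G} is at most $C\int a^3F^2\phi^2/\mathsf G$. Since $F^2\le\mathsf G^{26/5}$, we have
\[
 a^3F^2/\mathsf G\le\eps a^2F^2+C_\eps D^{-36/5}.
\]
The integral of $D^{-36/5}$ is bounded by a constant times the number of cores, because the area growth is at most $r^6$. The terms in $a^2U^2$ and $b^2U^2$ are controlled by \eqref{eq:stab} and \eqref{eq:gap}.

Rescale to $\Sigma_j$ and normalize $F$ so that $m_j$ becomes one. Using \eqref{eq:stab} for $\tau\int|A|^2U^2$ and completing the square, we obtain
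\begin{equation}\label{eq:sub}
 \frac{\tau_*-\tau}2\int|\nabla U|^2\le\frac1{(\beta+1)^2}\int\bigl(2\beta F\nabla U\cdot\nabla\phi+F^2|\nabla\phi|^2\bigr)+o(1)\|\phi\|_\infty^2 .
\end{equation}
Take $\phi$ to be $\chi$ times a spatial cutoff. By \eqref{eq:cut} and \eqref{eq:stab}, the weights $F\chi$ satisfy the bounds of Lemma~\ref{lem:cross} in $B_3$. Their mass within distance $\eta$ of $\Pi$ is therefore $O(\eta^2)+o(1)$ in $B_1$.

\step{Step 2: The singular weight.}
Let $h$ be a smooth convex function of the signed distance to $\Pi$. Choose it with $h\ge\theta$, with second derivative $O(1/\eta)$, and with $h=\theta+\dist(\cdot,\Pi)$ outside the $\eta$-neighborhood of $\Pi$. Outside that neighborhood, $|\nabla h|\ge c(\kappa)$ on $\supp F$.

Take $\phi=h^{-\beta}\psi^{\beta+1}\chi$, where $\psi$ is a cutoff between $B_{1/2}$ and $B_1$. The terms of \eqref{eq:sub} in which $\psi^{\beta+1}\chi$ is not differentiated add up to a multiple of
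\[
 -\int\nabla U^2\cdot\frac{\nabla h}h+\int U^2\frac{|\nabla h|^2}{h^2}=\int U^2\frac{\Delta h}h .
\]
The same identity gives Hardy's inequality,
\[
 \int U^2\frac{|\nabla h|^2}{h^2}\le4\int|\nabla U|^2+2\int U^2\frac{\Delta h}h .
\]
By Step 1 and the bound on $H$,
\[
 \int U^2\Delta h/h\le C_\theta\eta+o(1)\Bigl(1+\int|\nabla U|^2\Bigr).
\]
Apply Cauchy--Schwarz to the remaining terms of \eqref{eq:sub}, and use \eqref{eq:cut}. We get
\[
 \int F^2\chi^2h^{-2\beta-2}\psi^{2\beta+2}\le C\int_{B_1}F^2\chi^2h^{-2\beta}\psi^{2\beta}+C_\theta\eta+o(1),
\]
with $C=C(\beta,\kappa)$. Young's inequality absorbs the first term on the right, at the cost of $C\int_{B_1}F^2\chi^2\le C$. Let $j\to\infty$ and then $\eta\to0$. Since $h\lesssim\theta$ on $B_\theta$, the lemma follows.
\end{proof}

\section{\bf Growth of the curvature at a core}\label{sec:growth}

\subsection{Unbounded density}

Let $\Theta(z,r)=r^{-5}\int_{\Omega\cap B_r(z)}(1+|\nabla u|^2)$. The tensor $(1+|\nabla u|^2)I-2\nabla u\otimes\nabla u$ is divergence free in $\Omega$ and annihilates $\mathbf n$ on $\Gamma$. Hence
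\begin{equation}\label{eq:mono}
 \partial_r\Theta(z,r)=r^{-6}\int_{\Omega\cap B_r(z)}P+2r^{-5}\int_{\Omega\cap\partial B_r(z)}(\partial_ru)^2\ge0 .
\end{equation}

\begin{lemma}\label{lem:density}
We have $\inf_{z\in Z}\Theta(z,r)\to\infty$ as $r\to\infty$.
\end{lemma}

\begin{proof}
Suppose that this infimum increases to a finite limit $\Theta_*$. Choose $z_j\in Z$ with $\Theta(z_j,j^2)\le\Theta_*+1/j$, and put $r_j=j$. Let $S\ni0$ be the Hausdorff limit of $(Z-z_j)/r_j$, and let $V$ be its linear span. The surfaces $\Sigma_j$ have uniformly bounded area ratios. By \eqref{eq:E}, on bounded sets $\int_{\Sigma_j}|A|^2$ is bounded and the number of cores is $O(r_j^3)$.

Consider cores converging to a point $y\in S$. At every fixed rescaled radius, their densities tend to $\Theta_*$: the lower bound is the definition of $\Theta_*$, and the upper bound follows from monotonicity and inclusion of balls. By \eqref{eq:mono}, the limit varifold of $\Sigma_j$ satisfies $(x-y)\cdot\nu=0$ almost everywhere. Thus $x\cdot\nu=0$ and $\nu\perp V$ almost everywhere.

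We claim that $\nu=\pm e$ almost everywhere, for a single $e$. Then $|\cU_{e,\kappa_0/2}\cap B_{r_j}(z_j)|=o(r_j^5)$, contradicting Corollary~\ref{cor:DG}. The claim is clear if $\dim V\ge5$.

If $\dim V\le4$, the area ratio bounds show that $V$ carries no mass. Outside $V$, Lemma~\ref{lem:layers} gives smooth convergence with finite multiplicity. The limit is an embedded stable minimal hypersurface $\mathcal C\times V$, where $\mathcal C\subset V^\perp$ is a cone that is smooth away from the origin. If $\dim V\le3$, Simons' theorem \cite{Sim} shows that each component of $\mathcal C$ is a hyperplane. By embeddedness there is at most one component.

If $\dim V=4$, then $\mathcal C$ is a finite union of rays in a plane. Let $\Pi$ be the hyperplane spanned by $V$ and one ray. Let $\alpha_j$ be $\zeta(D/(2L))$ times a cutoff in $\nu$ that isolates the normals of $\Pi$. These weights have bounded energy. Their limiting marginal is constant on each half of $\Pi$ and belongs to $H^1_{\rm loc}$. So it is a positive constant, and $\Pi$ is a wall. A second such hyperplane would have mass comparable to $\eta$ within distance $\eta$ of $\Pi$. This contradicts Lemma~\ref{lem:cross} and proves the claim.
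\end{proof}

\subsection{Unbounded curvature energy}

\begin{proposition}\label{prop:growth}
We have $\inf_{z\in Z}r^{-3}E(B_r(z))\to\infty$ as $r\to\infty$.
\end{proposition}

\begin{proof}
Suppose that $E(B_{r_j}(z_j))\le Kr_j^3$ with $r_j\to\infty$. Then $\int_{\Sigma_j\cap B_1}|A|^2\lesssim K$. The cutoff $\zeta(D/(2L))$ has Dirichlet energy $O(K)$ on $\Sigma_j\cap B_{3/4}$, and it removes area $o(1)$. Let $S\ni0$ again be the limit of the rescaled cores.

\step{Step 1: Infinite area at the points of $S$.}
The gradient of $\vartheta=\one_\Omega\,\zeta(\dist(\cdot,\Gamma)-1)$ is supported within a bounded distance of $Z$, by Lemma~\ref{lem:layers}. So its $L^1$ norm on $B_{3r_j/4}(z_j)$ is $O(r_j^3)$. By the relative isoperimetric inequality, one of $\vartheta$ and $1-\vartheta$ has integral $O(r_j^{18/5})$ on that ball.

If it were $1-\vartheta$, then $\cS$ would have volume $O(r_j^{18/5})$ there, contradicting Corollary~\ref{cor:DG}. Hence $\Omega\setminus\cS$ has volume $o(r_j^5)$. By Lemma~\ref{lem:density}, the area of $\Sigma_j$ tends to infinity in every neighborhood of every point of $S\cap B_{1/2}$.

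\step{Step 2: Walls through the points of $S$.}
Pass to a subsequence along which the areas of a countable base of sets of pairs $(x,\nu)$ converge in $[0,\infty]$. Call $(y,e')$ \emph{heavy} if every neighborhood of it has area tending to infinity. By Step 1, there is a heavy pair over each $y\in S\cap B_{1/8}$.

Let $(y,e')$ be heavy, with $y\in B_{1/8}$. Multiply $\zeta(D/(2L))$ by cutoffs to $\{|\nu-e'|\le\delta_j\}$ and $\{|(x-y)\cdot\nu|\le\delta_j\}$. The resulting weight has Dirichlet energy $O(K\delta_j^{-2})$. If $\delta_j\to0$ slowly, this is negligible compared with its mass. After we normalize the mass, the marginal converges to a positive constant. So the hyperplane through $y$ with normal $e'$ is a wall in $B_{1/2}$, and its weights have $\mathfrak e=0$.

By Lemma~\ref{lem:cross}, two such walls cannot cross in $B_{1/2}$. Let $(0,e)$ be heavy. It follows that every heavy pair $(y,e')$ satisfies $|e'\mp e|\lesssim|y|$.

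Fix a small $\kappa\le\kappa_0/8$. There is $s_0>0$ such that every heavy normal over $B_{20s_0}$ makes an angle at most $\kappa/8$ with $\pm e$. In particular, the area of $\Sigma_j\cap\{g_e\ge\kappa/4\}$ is bounded in $B_{16s_0}$.

\step{Step 3: The cores are negligible.}
Let $f_j$ be $\zeta(D/(2L))$ times a cutoff that equals one on $\{g_e\ge\kappa\}$ and vanishes on $\{g_e\le\kappa/2\}$. These weights satisfy the hypotheses of Lemma~\ref{lem:cross} for the wall through each $y\in S\cap B_{15s_0}$. Summing over an $\eta$-net of $S$, we get
\[
 \mathfrak m\bigl(\{\dist(\cdot,S)<\eta\}\cap B_{14s_0}\bigr)=O(\eta^2).
\]
Let $\psi$ be a cutoff between $B_{12s_0}$ and $B_{13s_0}$. Apply \eqref{eq:tiltI}, at level $\kappa_0$ and with $s=s_0r_j$, to the rescaling of
\[
 \phi=\frac\psi J\sum_{i=1}^J\Bigl(1-\zeta\bigl(2^i\dist(\cdot,S)/\eta\bigr)\Bigr).
\]
This gives $\limsup_jr_j^{-3}N(B_{12s_0r_j}(z_j))\le C(1/J+\eta^2)$. Hence $N(B_{12s_0r_j}(z_j))=o(r_j^3)$.

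\step{Step 4: Contradiction.}
Apply Lemma~\ref{lem:decay} to family (i) at the scales $s_0r_j$. Take $m_j=Cr_j^5$, let $\Lambda_j\to\infty$ slowly, and use the wall through the origin. Since $F$ is bounded below on $\{g_e\ge\kappa_0/4\}$, we obtain
\[
 \limsup_jr_j^{-5}\,|\cU_{e,\kappa_0/2}\cap B_{\theta s_0r_j}(z_j)|\le C\theta^{26/5}
\]
for all small $\theta$, with $C$ independent of $\theta$. Corollary~\ref{cor:DG} bounds the left side below by $c(\theta s_0)^5$. This is a contradiction for small $\theta$.
\end{proof}

\section{\bf Proof of Theorem~\ref{thm:main}}\label{sec:proof}

By Lemma~\ref{lem:layers}, it suffices to contradict the standing assumption $Z\ne\varnothing$. Indeed, once $D^2u\equiv0$, each component of $\Omega$ is a slab of width two, and disjoint slabs are parallel.

\step{Step 1: Tilted layers with bounded gaps.}
By Proposition~\ref{prop:growth} and Lemma~\ref{lem:core}, for any $K$ we can fix $\rho$ so that $\int_{B_\rho(z)}\widetilde T\ge K\rho^3$ for all $z\in Z$ and all $e$. The balls $B_\rho(z)$, $z\in Z_\rho$, have bounded overlap. For large $K$, the term containing $M=\rho^3$ in \eqref{eq:tilt} is therefore absorbed. For every $e$ we obtain
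\begin{equation}\label{eq:dense}
 \sum_{z\in Z}\phi(z)^2\le C\int_{\cU_e}|\nabla\phi|^2+C\Err_s(\phi).
\end{equation}
From now on, constants may depend on $\rho$. At points of $\cU_e$ far from $Z$, we have $w\le\rho$ and $g_e\ge2/\rho$. So $g_e\ge1/\rho$ at their foot points.

We fix the remaining parameters in the following order.
\begin{itemize}
\item A small $\kappa\le1/(2\rho)$, and a finite $\kappa/4$-net $\mathfrak E$ of the unit sphere.
\item The exponents $A_0=200(\#\mathfrak E+2)$ and $\beta=A_0$.
\item A number $\theta<1/500$ with $C(\beta,\kappa)\theta^2<1/4$, where $C(\beta,\kappa)$ is the constant of Lemma~\ref{lem:decay}.
\end{itemize}
For $e\in\mathfrak E$, let $F_e\chi$ be the weight of family (ii). Given a large $q$, put $\Lambda=q^3$, $V=w^{-q}$ and $\alpha=V\chi$. All these weights are at most one, since $w\ge2$. On $\cU_e\cap\{D\ge2\Lambda\rho+C_0\rho\}$, both $F_e\chi$ and $\alpha$ are at least $c(q)>0$.

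\step{Step 2: Choice of a core and a scale.}
Fix $q$ and a large number $M$, and consider balls centered at a fixed core. Since $N$ has polynomial growth, there are arbitrarily large $R$ with $N(B_{4R})\lesssim N(B_R)$. Consider the $k\approx\frac12\log_2R$ dyadic scales $s\in[\sqrt R,R/10]$. Say that $s$ is \emph{$e$-bad} for $z\in Z\cap B_R$ if
\[
 |\cU_e\cap B_{4s}(z)|\le Ms^2N(B_s(z)).
\]
Let $J=\lceil k/(4\#\mathfrak E)\rceil$. For each $z$ with at least $J$ such scales, choose $J$ of them, and let $\phi_z$ be the average of $1-\zeta(|x-z|/s)$ over these scales. Put $\phi=\max_z\phi_z$.

At a fixed scale $s$, choose a maximal $2s$-separated set among the cores for which $s$ is $e$-bad. The corresponding balls of radius $s$ are disjoint. The balls of radius $4s$ cover the $2s$-neighborhood of all these cores. Hence
\[
 \int_{\cU_e}|\nabla\phi|^2\lesssim MkJ^{-2}N(B_{2R}).
\]
Also $\|\nabla\phi\|_\infty\lesssim R^{-1/2}$. By \eqref{eq:dense} with $\Err_R$, the number of cores having at least $J$ $e$-bad scales is $o(N(B_R))$ as $R\to\infty$. So for large $R$ there is a core $z$ for which at most $k/4$ scales are bad for some $e\in\mathfrak E$.

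Now consider the nondecreasing functions of $t$
\[
 N(B_t(z)),\qquad 1+\int_{\Sigma\cap B_t(z)}\alpha^2,\qquad
 1+\int_{\Sigma\cap B_t(z)}F_e^2\chi^2\quad(e\in\mathfrak E).
\]
Each of them, say $m$, takes values in $[1,R^7]$ for $t\le R$. By telescoping, the inequality
\begin{equation}\label{eq:doubling}
 m(5s)\le\theta^{-A_0}m(\theta s/100)
\end{equation}
fails for at most $43k/A_0$ of our scales. Thus some scale $s$ is not bad for any $e$ and satisfies \eqref{eq:doubling} for all these functions. For every $e\in\mathfrak E$, Step 1 and \eqref{eq:doubling} for $N$ give
\[
 \min\Bigl\{\int_{\Sigma\cap B_{5s}(z)}\alpha^2,\ \int_{\Sigma\cap B_{5s}(z)}F_e^2\chi^2\Bigr\}
 \ge\bigl(c(q)Ms^2-C(q)\bigr)N(B_s(z)).
\]

Put $r=s/100$. Let $q=q_j\to\infty$, taking $M$ and then $R$ large for each $j$. We obtain cores $z_j$ and radii $r_j\to\infty$ with the following property. If $\omega$ is $\alpha$ or any of the weights $F_e\chi$, and $m_j(\omega)=\int_{\Sigma\cap B_{5r_j}(z_j)}\omega^2$, then
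\begin{equation}\label{eq:good}
 \int_{\Sigma\cap B_{\theta r_j}(z_j)}\omega^2\ge\tfrac12\theta^{A_0}m_j(\omega),\qquad
 \Lambda_j^4N(B_{15r_j}(z_j))=o\bigl(r_j^{-2}m_j(\omega)\bigr).
\end{equation}

\step{Step 3: Construction of a wall.}
Test \eqref{eq:gap} with $2qw^{-2q-1}\eta$, where $\eta\ge0$ is supported in $\supp\chi$. There $w/D\le2q^{-3}$. We get
\begin{equation}\label{eq:V}
 \int\nabla V^2\cdot\nabla\eta+\int\bigl(4|\nabla V|^2+2q|A|^2V^2\bigr)\eta
 \le\frac Cq\int V^2\bigl(b^2\eta+b|\nabla\eta|\bigr).
\end{equation}
Rescale to $\Sigma_j$, and normalize $V$ so that $\int_{B_5}\alpha^2=1$. Take for $\eta$ the square of $\chi$ times a spatial cutoff. By \eqref{eq:gap}, \eqref{eq:cut} and \eqref{eq:good},
\[
 \int_{B_4}\bigl(|\nabla\alpha|^2+b^2\alpha^2+q|A|^2\alpha^2\bigr)\le C,\qquad
 \int_{B_4}V^2|\nabla\chi|^2\to0,\qquad \int_{B_\theta}\alpha^2\ge c>0 .
\]
In particular $\int_{B_4}|A|^2\alpha^2\to0$.

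Take a partition of unity $\sum_i\chi_i^2=1$ in the variables $(\nu,x\cdot\nu)$, with bounded overlap and with mesh $\delta_j\to0$. On $B_4$ we have $|\nabla\chi_i|\lesssim|A|/\delta_j$. If $\delta_j\to0$ slowly, the measure
\[
 \mathfrak r_j=\bigl(\delta_j^{-2}|A|^2\alpha^2+q^{-1}b^2\alpha^2+V^2|\nabla\chi|^2\bigr)\cH^5\llcorner B_4
\]
has total mass tending to zero. Choose $M_j\to\infty$ with $M_j\mathfrak r_j(B_4)\le1$. By pigeonholing, some $i$ satisfies
\[
 0<\int_{B_4}\chi_i^2\bigl(\alpha^2+|\nabla\alpha|^2\bigr)+M_j\mathfrak r_j(\supp\chi_i)\le C\int_{B_\theta}\chi_i^2\alpha^2 .
\]
Let $\alpha_j$ be $\chi_i\alpha$, normalized to have mass one in $B_\theta$. These weights have bounded energy. Their supports approach a hyperplane $\Pi$ that meets $B_{2\theta}$, and the normals on their supports converge uniformly to a normal of $\Pi$.

In \eqref{eq:V} take $\eta=\chi_i^2\chi^2\psi$, where $\psi\ge0$ is a test function on $\Pi\cap B_3$, extended constantly in the normal direction. The errors are controlled by $\mathfrak r_j(\supp\chi_i)$ and vanish after normalization. For the marginals, $|\nabla\varpi_j|^2\le(1+o(1))\sum|\nabla\alpha_j|^2$. By lower semicontinuity, their limit satisfies
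\[
 \Delta\varpi^2\ge4|\nabla\varpi|^2\quad\text{in }\Pi\cap B_3,\qquad \varpi\not\equiv0 .
\]
Hence $\varpi$ is locally bounded, and $\log(\varpi^2+\eps)$ is subharmonic for every $\eps>0$. So $\log\varpi$ is subharmonic and not identically $-\infty$. It is therefore finite outside a set of zero capacity, which means that $\Pi$ is a wall in $B_3$.

\step{Step 4: Contradiction.}
Choose $e\in\mathfrak E$ within distance $\kappa/4$ of the normal of $\Pi$. By \eqref{eq:good}, Lemma~\ref{lem:decay} applies to $F_e\chi$. Comparing its conclusion with the first bound in \eqref{eq:good}, we find
\[
 \tfrac12\theta^{A_0}\le C(\beta,\kappa)\,\theta^{2A_0+2}\le\tfrac14\theta^{A_0}.
\]
This contradiction proves Theorem~\ref{thm:main}.\qed

\begin{remark}\label{rem:seven}
Two points of the proof fail in $\R^7$. First, Theorem~\ref{thm:LZ} is false there, because of the De Silva--Jerison cone \cite{DSJ}. Second, the exponent in family (i) of Lemma~\ref{lem:decay} must exceed the dimension of the layers. For five-dimensional layers we used $26/5>5$. For six-dimensional layers, the same computation gives only exponents below $3+\sqrt3<6$.
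\end{remark}

\end{document}
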